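# Range Mode and Set Intersection Beyond Polynomial Time–Space Tradeoffs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krizanc, Morin and Smid showed in 2003 that range mode queries on a list or tree of size $n$ can be answered in time about $T$ with space about $n^2/T^2$. This tradeoff has since been improved only by polylogarithmic factors, and the same tradeoff was conjectured to be optimal for set disjointness. We show that for fast queries the saving in space can be superpolynomial in the query time. For both problems:

- time $O(\log^2 n)$ is possible with space $n^2/2^{\Omega(\sqrt{\log n/\log\log n})}$;
- time $O(n^\varepsilon)$ is possible with space $n^{2-\Omega(\sqrt{\varepsilon}/\log(1/\varepsilon))}$.

In particular, no lower bound of the form $S\,T^k\ge n^{2-o(1)}$ holds for any constant $k$. The main tool is a new bilinear identity for inner products.

## 1. Introduction

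In the *range mode* problem we preprocess a labelled list or tree with $n$ nodes. A query gives two nodes and asks for a most frequent label on the path between them. In *set intersection counting* we preprocess a family of nonempty sets of total size $n$. A query names two sets and asks for the size of their intersection. *Set disjointness* asks only whether this size is zero.

We use the word RAM with $\Theta(\log n)$-bit words. Space $S$ is measured in words, and $T$ is the worst-case query time. Logarithms have base 2, and $n$ is sufficiently large.

### 1.1 Previous results

Krizanc, Morin and Smid [KMS] introduced range mode and range median queries and asked for better data structures or lower bounds. For range median on lists, the optimal query time with linear space is now known [BGJS, JL]. For range mode, their bound of $O(n^{2-2\varepsilon})$ space and $O(n^\varepsilon\log n)$ time has stood up to polylogarithmic factors.

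- Petersen [P] removed the logarithm from the query time on lists, for $\varepsilon<1/2$.
- Petersen and Grabowski [PG] obtained constant time on lists with space $O(n^2\log\log n/\log^2 n)$.
- Chan, Durocher, Larsen, Morrison and Wilkinson [CDLMW] obtained time $O(T)$ on lists with space $O(n+n^2/(T^2\log n))$.
- On trees, the query time with linear space was reduced to $O(\sqrt{n/\log n})$ in [DSST, R].

The known cell-probe lower bound is $T=\Omega(\log n/\log(S\log n/n))$ [GJLT].

Set disjointness has the same classical tradeoff [CP]. The *Strong SetDisjointness Conjecture* of Goldstein, Kopelowitz, Lewenstein and Porat [GKLP] asserts that $S=\tilde\Omega(n^2/T^2)$.

Alman and Vassilevska Williams [AV] recently gave a data structure for inner products as part of their subquadratic 3SUM algorithm. For $n$ vectors of dimension $D\le n^{1/18}$, it has size $O(n^2/D^{0.063})$ and query time $O(D^{0.437})$. More generally, for every $q>0$ they obtain time $O(D^q)$ with size $O(n^2/D^\gamma)$ for some $\gamma>0$. With standard hashing, this already contradicts the conjecture by a small polynomial factor, and we claim no credit for that qualitative fact. Karingula and Lovett [KL] simplified the algorithm of [AV]. Chan, Itakura, Ma and Yu [CIMY] obtained truly subquadratic space with arbitrarily small polynomial query time for the related 3SUM-Indexing problem.

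### 1.2 New results

For a parameter $K$, put $\lambda=\log n/\log K$ and

$$
E(n,K)=\begin{cases}
1 & \text{if } \log K\le c\sqrt{\log n/\log\log n},\\[2pt]
K^{C(\log\lambda)^2/\lambda} & \text{otherwise.}
\end{cases}
$$

Each statement below holds for some absolute constants $c,C>0$. Replacing $K$ by a fixed power of $K$ changes only these constants. All our data structures are deterministic and exact, and can be built in polynomial time.

**Theorem 1 (range mode).** Let $\log n\le K\le n^c$. A labelled list or tree with $n$ nodes can be stored in space $O(n^2/K)$ so that a mode of any path, and its frequency, can be found in time $O(E(n,K)\log^4K)$.

**Theorem 2 (set intersection).** Let $\log n\le K\le n^c$. A family of sets of total size $n$ can be stored in space $O(n^2/K)$ so that the size of the intersection of any two of them can be found in time $O(E(n,K)\log^3K)$.

Both follow from a general statement about low-rank matrices.

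**Theorem 3 (inner products).** Let $4\le K\le n^c$. Let $x_1,\dots,x_n,y_1,\dots,y_n$ be integer vectors of dimension at most $K$ with entries of magnitude $n^{O(1)}$. They can be stored in space $O(n^2/K)$ so that any $\langle x_i,y_j\rangle$ can be computed in time $O(E(n,K)\log^3K)$.

For range mode and set intersection we obtain the following bounds.

| Query time | Classical space bound | This paper |
|---|---|---|
| $O(T)$, where $(\log\log n)^4\le T\le(\log n/\log\log n)^2$ | $n^2/\mathrm{polylog}\,n$ | $n^2/2^{\Omega(T^{1/4})}$ |
| $O(\log^2 n)$ | $n^2/\mathrm{polylog}\,n$ | $n^2/2^{\Omega(\sqrt{\log n/\log\log n})}$ |
| $O(n^\varepsilon)$, for a small constant $\varepsilon$ | $n^{2-2\varepsilon-o(1)}$ | $n^{2-\Omega(\sqrt\varepsilon/\log(1/\varepsilon))}$ |

The first row takes $\log K=\max(\log\log n,\,cT^{1/4})$, and the second row is its endpoint. For the third, $K=n^\delta$ gives

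$$
S=O(n^{2-\delta}),\qquad T=n^{O(\delta^2\log^2(1/\delta))}.
$$

Consequently, **for every constant $k$, both problems have data structures with $S\,T^k\le n^{2-\Omega(1)}$.** The conjecture of [GKLP] therefore cannot be repaired by changing its exponent.

The constant $c$ is very small. We do not improve the known bounds for linear space or for strictly constant query time.

### 1.3 Method and credit

Building on [AV] and on an identity of Schönhage [S], Karingula and Lovett write every entry of a small matrix product as a sum of a few *shared* products minus a *private* correction. They then apply this rule recursively. We use the same recursion.

What matters is the *sharing ratio*: the number of outputs divided by the number of shared products. For matrices with $a$ rows, the rule of [KL] has sharing ratio $O(\log a)$. Our main contribution is a rule with sharing ratio $a^{\Omega(1/\log\log a)}$ in which every output still uses only $\mathrm{polylog}\,a$ shared products.

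To see the effect, note that the recursion has depth $\Theta(\log K)$, which forces $\log a=O(\lambda)$. With the rule of [KL], each shared step saves a factor $O(\lambda)$ in space and multiplies the number of reads by six. Saving a factor $K$ in this way costs time $K^{\Omega(1/\log\lambda)}$. At polylogarithmic query time, that limits $K$ to $2^{O((\log\log n)^2)}$. The new rule replaces the exponent $1/\log\lambda$ by $(\log\lambda)^2/\lambda$.

The rule superimposes many matrix products on one finite abelian group and gives each product its own direction. Along that direction, the product occupies high frequencies, while the interference from all the others is confined to low frequencies. Separating characters by restricting them to lines is an idea from matching vector codes [Y, E, DGY].

The reductions in Sections 4 and 5 use standard hashing modulo primes. They also use centroid decomposition and the observation about modes of unions from [KMS].

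## 2. The multiplication rule

We start with a standard set design, as in [NW].

**Lemma 4.** For every integer $b\ge1$ there are $4^b$ subsets of $[96b]$, each of size $3b$, any two of which share fewer than $b$ elements.

*Proof.* Consider words of length $3b$ over an alphabet of size 32. A fixed word agrees in at least $b$ positions with at most $\binom{3b}{b}32^{2b}\le 8^b32^{2b}$ words. Greedy selection therefore gives at least $32^{3b}/(8^b32^{2b})=4^b$ words that pairwise agree in fewer than $b$ positions. Replace each word $z$ by the set $\{(i,z_i):i\in[3b]\}\subseteq[3b]\times[32]$. ∎

From now on $b\ge16$ is a power of two, and

$$
M=4b,\qquad d=4b^2,\qquad h=96b,\qquad a=2^bM^{h-1}.
$$

Note that $d$ is a power of four. Let $\mathbb F$ be a field containing a primitive $M$-th root of unity $\zeta$. In particular, $M$ is invertible in $\mathbb F$.

**Lemma 5 (the rule).** Let $X=(x_1,\dots,x_a)$ and $Y=(y_1,\dots,y_a)$ range over tuples of vectors in $\mathbb F^d$. There exist

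- a set $P$ with $|P|\le a^2/2^b$, and linear forms $\alpha_p(X)$ and $\beta_p(Y)$ for $p\in P$;
- for each $(i,j)\in[a]^2$, a set $P_{ij}\subseteq P$ of size $M^2$, and linear maps $A_{ij}(X)$ and $B_{ij}(Y)$ with values in $\mathbb F^{d/4}$,

such that for all $X,Y,i,j$,

$$
\langle x_i,y_j\rangle=\frac1{M^2}\sum_{p\in P_{ij}}\alpha_p(X)\,\beta_p(Y)-\big\langle A_{ij}(X),B_{ij}(Y)\big\rangle. \tag{1}
$$

*Proof.* **Directions and frequencies.** Let $R_r\subseteq[h]$, for $r\in[4^b]$, be the sets of Lemma 4. Let $G=\mathbb Z_M^h$, and let $e_r\in G$ be the indicator vector of $R_r$. Define two disjoint subsets of $\mathbb Z_M$:

$$
\mathcal L=\{0,\dots,b-1\},\qquad \mathcal H=\{b,\dots,3b-1\}.
$$

For $f\in\mathcal H$, let $w_{r,f}\in G$ be the indicator vector of the $f$ smallest elements of $R_r$. Then

$$
\langle w_{r,f},e_r\rangle=f,\qquad \langle w_{r',f},e_r\rangle\in\mathcal L\quad\text{for } r'\ne r. \tag{2}
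$$

Since $|\mathcal H|^2=d$, we may index the coordinates of $\mathbb F^d$ by pairs $(f,g)\in\mathcal H^2$.

**Placing the vectors.** An *$r$-line* is a coset of the subgroup generated by $e_r$. Each $r$-line has $M$ points, and there are $N=M^{h-1}$ such lines.

Split $X$ into $2^b$ groups of $N$ vectors, and do the same with $Y$. Identify the $4^b$ indices $r$ with the pairs consisting of an $X$-group and a $Y$-group. For each $r$, fix a bijection between the $r$-lines and the $X$-group of $r$. For $u\in G$, write $x^{r,u}$ for the vector assigned to the $r$-line through $u$. Define $y^{r,v}$ in the same way from the $Y$-group of $r$.

**The shared forms.** Let $P=G\times G$. Since $16b^2\le2^b$ for $b\ge16$,

$$
|P|=M^2N^2=\frac{16b^2}{4^b}\,a^2\le \frac{a^2}{2^b}.
$$

Put $\chi_{r,f,g}(u,v)=\zeta^{\langle w_{r,f},u\rangle+\langle w_{r,g},v\rangle}$, and define

$$
\alpha_{(u,v)}=\sum_r\sum_{f,g\in\mathcal H}x^{r,u}[f,g]\;\chi_{r,f,g}(u,v),
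$$

$$
\beta_{(u,v)}=\sum_r\sum_{f,g\in\mathcal H}y^{r,v}[f,g]\;\chi_{r,f,g}(u,v)^{-1}.
$$

**Restriction to a plane.** Fix $(i,j)$. Let $r$ be the pair of groups containing $x_i$ and $y_j$. Choose points $u$ and $v$ on the $r$-lines assigned to $x_i$ and $y_j$, respectively, and let

$$
P_{ij}=\{(u+\sigma e_r,\;v+\tau e_r):\sigma,\tau\in\mathbb Z_M\}.
$$

On this set, regard $\alpha$ and $\beta$ as functions of $(\sigma,\tau)$. They have unique Fourier expansions

$$
\alpha=\sum_{f,g\in\mathbb Z_M}\hat A[f,g]\,\zeta^{f\sigma+g\tau},\qquad
\beta=\sum_{f,g\in\mathbb Z_M}\hat B[f,g]\,\zeta^{-f\sigma-g\tau}.
$$

The coefficients $\hat A$ are linear in $X$, and the coefficients $\hat B$ are linear in $Y$. Orthogonality of characters gives

$$
\frac1{M^2}\sum_{p\in P_{ij}}\alpha_p\beta_p=\sum_{f,g\in\mathbb Z_M}\hat A[f,g]\,\hat B[f,g]. \tag{3}
$$

We determine which coefficients each term contributes to.

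1. *Terms with index $r$.* We have $x^{r,u+\sigma e_r}=x_i$ and $y^{r,v+\tau e_r}=y_j$. By (2), the term $(r,f,g)$ of $\alpha$ equals $x_i[f,g]\,\chi_{r,f,g}(u,v)\,\zeta^{f\sigma+g\tau}$. The corresponding term of $\beta$ equals $y_j[f,g]\,\chi_{r,f,g}(u,v)^{-1}\zeta^{-f\sigma-g\tau}$. Each contributes only at $(f,g)\in\mathcal H^2$.

2. *Terms of $\alpha$ with index $r'\ne r$.* The vector $x^{r',u+\sigma e_r}$ does not depend on $\tau$. By (2), such a term is a function of $\sigma$ times $\zeta^{g'\tau}$ for some $g'\in\mathcal L$. It contributes to $\hat A$ only on $\mathbb Z_M\times\mathcal L$.

3. *Terms of $\beta$ with index $r'\ne r$.* Symmetrically, such a term is a function of $\tau$ times $\zeta^{-f'\sigma}$ for some $f'\in\mathcal L$. It contributes to $\hat B$ only on $\mathcal L\times\mathbb Z_M$.

Thus $\hat A$ is supported on $\mathcal H^2\cup(\mathbb Z_M\times\mathcal L)$, and $\hat B$ is supported on $\mathcal H^2\cup(\mathcal L\times\mathbb Z_M)$. These two sets intersect in $\mathcal H^2\cup\mathcal L^2$.

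On $\mathcal H^2$ only the terms with index $r$ contribute, so there $\hat A[f,g]\hat B[f,g]=x_i[f,g]\,y_j[f,g]$. The right side of (3) therefore equals

$$
\langle x_i,y_j\rangle+\sum_{f,g\in\mathcal L}\hat A[f,g]\,\hat B[f,g].
$$

Let $A_{ij}$ and $B_{ij}$ be the restrictions of $\hat A$ and $\hat B$ to $\mathcal L^2$. They have $b^2=d/4$ coordinates, and (1) follows. ∎

All objects in this construction can be computed with $a^{O(1)}$ operations.

## 3. The inner product data structure

We apply (1) recursively. A private step divides the dimension by four and makes one recursive call. A shared step makes $M^2$ calls, but divides the number of possible queries by at least $2^b$. After $t$ shared steps we store all answers.

**Proposition 6.** Let $\ell,t\ge1$ be integers with $a^\ell\le n^{1/4}$. Let $q=n^{O(1)}$ be a prime with $q\equiv1\pmod M$. Then vectors $x_1,\dots,x_n,y_1,\dots,y_n$ of dimension $4^\ell$ over $\mathbb F_q$ can be stored in space

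$$
O\big(2^{\ell-bt}n^2+n^{3/2}\big)
$$

so that any $\langle x_i,y_j\rangle$ can be computed in time

$$
O\Big(\ell\,M^{2t}\sum_{j<t}\binom{\ell}{j}\Big).
$$

*Proof.* The field $\mathbb F_q$ contains a primitive $M$-th root of unity, so Lemma 5 applies. Pad both sides with zero vectors until their number $n'\le2n$ is a multiple of $a^\ell$.

**Construction.** An *instance* of shape $(m,D)$ consists of $m$ left vectors and $m$ right vectors of dimension $D$, where $D$ is a power of four. We build a tree of instances whose root has shape $(n',4^\ell)$. Each edge is *shared* or *private*. A node of shape $(m,D)$ is treated as follows.

- If its path from the root has $t$ shared edges, it is a *table leaf* and stores all its $m^2$ inner products.
- Otherwise, if $D<d$, it is a *vector leaf* and stores its vectors.
- Otherwise it is internal.

At an internal node, split each side into $m/a$ bands of $a$ vectors. Split the coordinates into $D/d$ chunks of length $d$. Let $X_{I,s}$ be left band $I$ restricted to chunk $s$, and define $Y_{J,s}$ likewise. The node has two kinds of children.

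- For each $p\in P$ there is a shared child of shape $(m/a,D/d)$. Its $I$-th left vector is $(\alpha_p(X_{I,s}))_s$, and its $J$-th right vector is $(\beta_p(Y_{J,s}))_s$.
- For each $(i,j)\in[a]^2$ there is a private child of shape $(m/a,D/4)$. Its $I$-th left vector is the concatenation of the $A_{ij}(X_{I,s})$ over all $s$. Its $J$-th right vector is the concatenation of the $B_{ij}(Y_{J,s})$.

A node of depth $k$ has $m=n'/a^k$ and $D\le4^{\ell-k}$. Internal nodes therefore have depth less than $\ell$, and all the divisions above are exact.

**Queries.** Suppose we want the inner product of vector $i$ of left band $I$ and vector $j$ of right band $J$. We ask the query $(I,J)$ at the $M^2$ shared children $p\in P_{ij}$ and at the private child $(i,j)$. We divide the sum of the shared answers by $M^2$ and subtract the private answer. Summing (1) over the chunks shows that the result is correct.

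**Space.** Give a node of shape $(m,D)$ weight $m^2$. The private children of an internal node have total weight $m^2$. Its shared children have total weight at most $2^{-b}m^2$.

The *pattern* of a node is the sequence of edge types on its path from the root. By induction, the nodes with a given pattern containing $t$ shared edges have total weight at most $2^{-bt}n'^2$. The pattern of a table leaf ends in a shared edge, so it is determined by the positions of its shared edges. There are at most $2^\ell$ such patterns. Hence the tables occupy $O(2^{\ell-bt}n^2)$ words.

Every node has at most $2a^2$ children. The total number of vector coordinates over all nodes is thus at most

$$
\sum_{k=0}^{\ell}(2a^2)^k\cdot\frac{2n'}{a^k}\cdot4^{\ell-k}\le4n'(2a)^\ell\le 4n'a^{2\ell}=O(n^{3/2}).
$$

This bounds the space for the vector leaves. It also bounds the number of nodes, and hence the number of pointers. The lists $P_{ij}$ are stored once, in $a^2M^2\le a^3\le n$ words.

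**Time.** A query visits at most $M^{2j}$ nodes with a given pattern containing $j$ shared edges. There are at most $(\ell+1)\binom\ell j$ such patterns. A visited node that is not a table leaf has $j<t$. It costs $O(M^2)$ time, including any lookups in children that are table leaves. (A vector leaf costs $O(d)=O(M^2)$.) Summing over $j<t$ gives the stated bound. ∎

**Proof of Theorem 3.** Let $\ell=\lceil\log_4K\rceil$, so that $\frac12\log K\le\ell\le\log K$. Pad the vectors to dimension $4^\ell$.

For $b\ge16$ we have $\log a\le b+96b\log(4b)\le150\,b\log b$. Call a power of two $b\ge16$ *admissible* if

$$
600\,\ell\,b\log b\le\log n.
$$

For an admissible $b$ we have $a^\ell\le n^{1/4}$. If $c$ is small enough, $b=16$ is admissible.

Given an admissible $b$, take a power of two $Q=n^{O(1)}$ that is at least $4b$ and exceeds twice the magnitude of every inner product. By Linnik's theorem [L], there is a prime $q\equiv1\pmod Q$ with $q\le Q^{O(1)}$. Each inner product is determined by its residue modulo $q$. Both $q$ and a suitable root of unity can be found by exhaustive search in polynomial time.

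Apply Proposition 6 with $t=\lceil3\ell/b\rceil$. The space is $O(n^2/4^\ell+n^{3/2})=O(n^2/K)$. It remains to choose $b$. Let $b^*$ be the least power of two that is at least $\max(16,3\ell)$.

*Case 1: $b^*$ is admissible.* Take $b=b^*$. Then $t=1$, and the query time is $O(\ell b^2)=O(\log^3K)$. Since $b^*\le16\ell$, this case applies whenever $\log K\le c\sqrt{\log n/\log\log n}$, provided $c$ is small enough.

*Case 2: $b^*$ is not admissible.* Take the largest admissible $b$. Then $16\le b<3\ell$, so $3\ell/b\le t\le6\ell/b\le\ell$. The standard binomial estimate gives

$$
\sum_{j\le t}\binom\ell j\le(3\ell/t)^t\le b^t.
$$

The query time is therefore

$$
O\big(\ell(16b^3)^t\big)=O(\ell\,b^{4t})=O\big(\ell\,K^{24(\log b)/b}\big).
$$

Since $b$ is admissible, $b\le\lambda$. Since $2b$ is not admissible, $1200\,b\log(2b)>(\log n)/\ell\ge\lambda$. Together these give $(\log b)/b=O((\log\lambda)^2/\lambda)$, as required. ∎

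## 4. Counting sums in a short window

Our applications involve short lists of large integers. The next lemma reduces questions about such lists to inner products of small dimension.

**Lemma 7.** Let $K$ be an integer with $\log n\le K\le n^c$. Suppose we are given:

- for each $u\in[n]$, lists $X_u$ and $Y_u$, each of at most $K$ integers from $[-n^3,n^3]$;
- for each $(u,v)\in[n]^2$, an interval $W_{uv}\subseteq[-n^3,n^3]$ of at most $K$ consecutive integers.

There is a data structure of size $O(n^2/K)$ for the following query. Given $u$, $v$, a nonempty interval $Z\subseteq W_{uv}$ and $k\in[K]$, it returns

$$
\big|\{(i,j): i\le k,\ X_u[i]+Y_v[j]\in Z\}\big|
$$

in time $O(E(n,K)\log^3K)$. The intervals $W_{uv}$ are not stored. The caller guarantees that $Z\subseteq W_{uv}$.

*Proof.* Split $[n]$ into $\lceil n/K\rceil$ groups of at most $K$ consecutive indices. For an ordered pair of groups, consider all nonzero numbers

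$$
X_u[i]+Y_v[j]-z
$$

with $u$ in the first group, $v$ in the second, and $z\in W_{uv}$. There are at most $K^5$ such numbers. Each has at most $\log(3n^3)\le5K$ prime divisors. For large $n$ there are more than $5K^6$ primes below $K^7$. So some prime $p\le K^7$ divides none of these numbers. Store one such prime for each pair of groups, using $O(n^2/K^2)$ words.

Consider a query $(u,v,Z,k)$, and let $p$ be the prime stored for the groups of $u$ and $v$. Define vectors indexed by $s\in\mathbb Z_p$:

$$
x_u[s]=\big|\{(i,z):i\le k,\ z\in Z,\ z-X_u[i]\equiv s \pmod p\}\big|,
$$

$$
y_v[s]=\big|\{j:Y_v[j]\equiv s\pmod p\}\big|.
$$

Then $\langle x_u,y_v\rangle$ counts the triples $(i,j,z)$ with $i\le k$, $z\in Z$ and $X_u[i]+Y_v[j]\equiv z\pmod p$. By the choice of $p$, each such congruence is an equality. So this inner product is the desired count.

Call $(p,\ \min Z\bmod p,\ |Z|,\ k)$ the *type* of the query. Once the type is fixed, $x_u$ depends only on $u$, and $y_v$ depends only on $v$. There are at most $K^{16}$ types. For each type, apply Theorem 3 to the corresponding $2n$ vectors, with $K^{17}$ in place of $K$. The total space is $K^{16}\cdot O(n^2/K^{17})=O(n^2/K)$.

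A query looks up $p$, computes its type and makes one inner product query. Adjusting $c$ and $C$ gives the stated time. ∎

**Proof of Theorem 2.** Round $K$ up to an integer and rename the elements to lie in $[n]$. There are at most $n$ sets, and at most $n/K$ of them have more than $K$ elements. Store the answers for all pairs that involve one of these large sets, using $O(n^2/K)$ words.

For each remaining set $S_u$, let $X_u$ list its elements and let $Y_u$ list their negatives. All other lists are empty. Apply Lemma 7 with $W_{uv}=\{0\}$. The query with $Z=\{0\}$ and $k=K$ returns $|S_u\cap S_v|$. ∎

## 5. Range mode: proof of Theorem 1

A list is a path, so it suffices to treat trees. Round $K$ up to an integer and rename the labels to lie in $[n]$. Write $\mathrm{lab}(x)$ for the label of node $x$. Write $F(u,v)$ for the frequency of a mode on the path from $u$ to $v$.

### Step 1: Reduce to paths through a root

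Every tree has a *centroid*, a node whose removal leaves components of at most half the size. The whole tree is the only component of level 0. Deleting a centroid from each component of level $i$ gives the components of level $i+1$. Components of level $i$ have at most $n/2^i$ nodes.

Stop at level $H=\lceil\log K\rceil$, and store all answers inside each component of that level. This takes $O(n^2/K)$ words. For every node and level, also store the node's component, if it has one, and its index within that component.

Given a query $(u,v)$, find in $O(\log K)$ time the last level at which $u$ and $v$ lie in a common component. If this is level $H$, look up the answer. Otherwise the path lies in that component and passes through its centroid $o$. To handle this case, we build the following structure for each level $i<H$.

### Step 2: Estimate the frequency to within $K$

Root each component $\Gamma$ at its centroid. Choose a residue class modulo $K$ that contains the depths of at most $|\Gamma|/K$ nodes. Mark those nodes and the root.

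For a node $u$, let $u'$ be its nearest marked ancestor, possibly $u$ itself. Let $\mathrm{tail}(u)$ be the path from $u$ to $u'$ with $u'$ excluded. It has fewer than $K$ nodes. Store $u'$ and the labels of $\mathrm{tail}(u)$.

For every node and every marked node in the same component, store a mode of the path between them, together with its frequency. At level $i$ the number of such pairs is at most

$$
\sum_\Gamma|\Gamma|\big(|\Gamma|/K+1\big)\le \frac{n^2}{2^iK}+n.
$$

Now suppose the path from $u$ to $v$ passes through $o$. It is the disjoint union of $\mathrm{tail}(u)$, the path from $u'$ to $v'$, and $\mathrm{tail}(v)$. In constant time we can look up

$$
f=\max\{F(u,v'),\,F(u',v)\}.
$$

Then $f\le F(u,v)<f+K$, and there are two possibilities.

- If $F(u,v)=f$, the stored label that attains $f$ is a mode of the whole path.
- If $F(u,v)>f$, every mode occurs in both tails. Indeed, a label missing from $\mathrm{tail}(v)$ occurs at most $F(u,v')$ times on the path, and symmetrically for $\mathrm{tail}(u)$.

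### Step 3: Handle labels that occur in both tails

Let $\rho(x)$ be the number of occurrences of $\mathrm{lab}(x)$ on the path from $x$ to $o$, endpoints included. Define

$$
\kappa^+(x)=3n\,\mathrm{lab}(x)+\rho(x),
$$

$$
\kappa^-(y)=-3n\,\mathrm{lab}(y)+\rho(y)-\mathbf 1[\mathrm{lab}(y)=\mathrm{lab}(o)].
$$

Let $X_u$ list the values $\kappa^+(x)$ for $x\in\mathrm{tail}(u)$. Let $Y_v$ list the values $\kappa^-(y)$ for $y\in\mathrm{tail}(v)$. Nodes that belong to no component of this level get empty lists.

For each pair $(u,v)$ handled at this level, let $W_{uv}=\{f+1,\dots,f+K\}\subseteq[1,2n]$, with $f$ as in Step 2. For all other pairs let $W_{uv}=\{0\}$.

**Claim.** Let $(u,v)$ be handled at this level. If no sum of an element of $X_u$ and an element of $Y_v$ lies in $W_{uv}$, then $F(u,v)=f$. Otherwise $F(u,v)$ is the largest such sum in $W_{uv}$. If $\kappa^+(x)+\kappa^-(y)$ attains this largest sum, then $\mathrm{lab}(x)$ is a mode.

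*Proof.* Let $x\in\mathrm{tail}(u)$ and $y\in\mathrm{tail}(v)$. If their labels differ, then $\kappa^+(x)+\kappa^-(y)$ is negative or greater than $3n$, so it is not in $W_{uv}$.

If their labels agree, the sum is exactly the number of occurrences of that label on the path from $x$ to $y$, because this path passes through $o$. It is a subpath of the query path, so the sum is at most $F(u,v)$. If equality holds, the label is a mode.

Finally, suppose $F(u,v)>f$, and take any mode. By Step 2, its first occurrence $x$ on the query path lies in $\mathrm{tail}(u)$, and its last occurrence $y$ lies in $\mathrm{tail}(v)$. For this pair the sum equals $F(u,v)$, which lies in $W_{uv}$. The claim follows. ∎

Apply Lemma 7 to these lists and windows, with $K^2$ in place of $K$. A query proceeds as follows.

1. Test whether any sum lies in $W_{uv}$. If none does, return the stored label with frequency $f$.
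2. Otherwise, binary search over the intervals $Z=\{z,\dots,f+K\}$ with $z\in W_{uv}$ to find $F(u,v)$.
3. With $Z=\{F(u,v)\}$, binary search for the least $k$ that gives a nonzero count. Return the label of the $k$-th node of $\mathrm{tail}(u)$.

This makes $O(\log K)$ queries to the structure of Lemma 7. After adjusting $c$ and $C$, the total time is $O(E(n,K)\log^4K)$. The total space is

$$
O\Big(\frac{n^2}{K}\Big)+\sum_{i<H}O\Big(\frac{n^2}{2^iK}+nK+\frac{n^2}{K^2}\Big)=O\Big(\frac{n^2}{K}\Big).
$$

This proves Theorem 1. ∎

## 6. Open problems

1. Can range mode or set disjointness be solved with space $n^{2-\Omega(1)}$ and query time $n^{o(1)}$?
2. Is query time $n^{1/2-\Omega(1)}$ possible with linear space? Our encodings enlarge the input, so this method does not reach that case.
3. Can more than a polylogarithmic factor of space be saved with constant query time? Theorems 1 and 2 achieve this with time $(\log\log n)^{O(1)}$. The constant-time forms of the SetDisjointness Conjecture stated in [GKLP] are not settled here.

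## References

[AV] J. Alman and V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

[BGJS] G. S. Brodal, B. Gfeller, A. G. Jørgensen and P. Sanders. Towards optimal range medians. *Theoretical Computer Science*, 2011.

[CDLMW] T. M. Chan, S. Durocher, K. G. Larsen, J. Morrison and B. T. Wilkinson. Linear-space data structures for range mode query in arrays. *Theory of Computing Systems*, 2014.

[CIMY] T. M. Chan, R. Itakura, Z. Ma and Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

[CP] H. Cohen and E. Porat. Fast set intersection and two-patterns matching. *Theoretical Computer Science*, 2010.

[DGY] Z. Dvir, P. Gopalan and S. Yekhanin. Matching vector codes. *SIAM Journal on Computing*, 2011.

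[DSST] S. Durocher, R. Shah, M. Skala and S. V. Thankachan. Linear-space data structures for range frequency queries on arrays and trees. *Algorithmica*, 2016.

[E] K. Efremenko. 3-query locally decodable codes of subexponential length. *SIAM Journal on Computing*, 2012.

[GJLT] M. Greve, A. G. Jørgensen, K. D. Larsen and J. Truelsen. Cell probe lower bounds and approximations for range mode. *ICALP*, 2010.

[GKLP] I. Goldstein, T. Kopelowitz, M. Lewenstein and E. Porat. Conditional lower bounds for space/time tradeoffs. *WADS*, 2017. arXiv:1706.05847.

[JL] A. G. Jørgensen and K. G. Larsen. Range selection and median: tight cell probe lower bounds and adaptive data structures. *SODA*, 2011.

[KL] S. R. Karingula and S. Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

[KMS] D. Krizanc, P. Morin and M. Smid. Range mode and range median queries on lists and trees. arXiv:cs/0307034, 2003; *Nordic Journal of Computing*, 2005.

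[L] Yu. V. Linnik. On the least prime in an arithmetic progression, I and II. *Matematicheskii Sbornik*, 1944.

[NW] N. Nisan and A. Wigderson. Hardness vs randomness. *Journal of Computer and System Sciences*, 1994.

[P] H. Petersen. Improved bounds for range mode and range median queries. *SOFSEM*, 2008.

[PG] H. Petersen and S. Grabowski. Range mode and range median queries in constant time and sub-quadratic space. *Information Processing Letters*, 2009.

[R] O. Rata. Faster linear-space data structures for path frequency queries. arXiv:2604.18667, 2026.

[S] A. Schönhage. Partial and total matrix multiplication. *SIAM Journal on Computing*, 1981.

[Y] S. Yekhanin. Towards 3-query locally decodable codes of subexponential length. *Journal of the ACM*, 2008.
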